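# The singularities of Alexeev's compactification of $\mathcal A_g$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit binomial local equations for Alexeev's moduli stack of principally polarized stable semiabelic pairs, valid on all of its components. They are charts for a canonical coherent logarithmic structure, and they settle a conjecture of Poiret and Ranganathan. We then answer the question of whether the main component is normal. As a stack it is normal exactly when $g\le4$. For $g\ge8$ the map to its coarse space from the second Voronoi compactification is not even injective. Finally, every toric singularity, normal or not, occurs on the main component.

## 1. Introduction

We work over $\mathbb C$. Let $\mathfrak A=\overline{\mathcal{AP}}_g$ be Alexeev's stack of principally polarized stable semiabelic pairs $(G\curvearrowright P,\Theta)$. Let $\mathfrak A^{\rm main}$ be the closure of $\mathcal A_g$ in it, and $\overline A_g^{\rm main}$ the coarse space of $\mathfrak A^{\rm main}$.

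### What was known

Alexeev [A1] constructed $\mathfrak A$, stratified it by periodic pavings, and described its infinitesimal families using semigroup algebras. It is reducible for $g\ge4$ [A2]. The normalization of $\overline A_g^{\rm main}$ is the second Voronoi compactification,
$$\nu:\overline A_g^{\rm Vor}\longrightarrow\overline A_g^{\rm main}.$$
Olsson [O] gave the normalized main component a logarithmic moduli interpretation. The Voronoi stack is smooth for $g\le4$ and singular in codimension three for $g\ge5$ [DHS]. Two questions remained.

* **Is $\nu$ an isomorphism?** This is asserted in [A1, §5.11]. Later work retains only the statement about the normalization and records normality as open; see [CV, §1.2] and [N]. Nakamura [N] conjectures normality for the analogous spaces with level structure.
* **Does logarithmic geometry describe the other components?** Poiret and Ranganathan [PR, Conjecture D] conjecture that $\mathfrak A$ has a coherent log structure whose maximal fine faces are the components of its normalization.

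### The equations

Let $X$ be a lattice, $T=\operatorname{Hom}(X,\mathbb G_m)$, and $\Delta$ an $X$-periodic paving of $X_{\mathbb R}$ by lattice polytopes. Call the cells of codimension one *walls* and those of codimension two *joints*. Let $W$ and $J$ be the finite sets of walls and joints modulo translation.

For each joint $\tau$, list the walls around it in cyclic order $\rho_1,\dots,\rho_k$. Let $n_i\in X^\vee$ be the primitive form that is constant on $\rho_i$ and increases as $\rho_i$ is crossed in this order. The $n_i$ generate a two-dimensional subtorus $T_\tau\subset T$.

Co-orient the walls. Let $\partial:T^W\to T^J$, $(\partial g)_\tau=\prod g_{\rho_i}^{\pm1}$, be the coboundary map of the dual cell complex, and put
$$K_\Delta=\operatorname{im}\partial\ \cap\ \prod_{\tau\in J}T_\tau .$$
Define $Y_\Delta\subset K_\Delta\times\mathbb A^W$, with coordinates $(\gamma_\tau,t_\rho)$, by
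$$x(\gamma_\tau)\prod_{n_i(x)>0}t_{\rho_i}^{\,n_i(x)}=\prod_{n_i(x)<0}t_{\rho_i}^{-n_i(x)}\qquad(\tau\in J,\ x\in X).\tag{1}$$
Since $K_\Delta$ is diagonalizable, these equations present a finitely generated monoid $H_\Delta$ with $Y_\Delta=\operatorname{Spec}\mathbb C[H_\Delta]$. This monoid need not be cancellative.

As in [PR], a face $F$ of a chart monoid $H$ defines a closed subscheme $\operatorname{Spec}\mathbb C[F]\subset\operatorname{Spec}\mathbb C[H]$, with log structure given by $F$. We take faces étale locally, which allows a component to cross itself. They glue to a finite unramified cover $\mathcal F$, whose fibre over a point is the set of faces of the stalk of the log structure. A *saturated face* is a connected component of the fine saturation $\mathcal F^{\rm fs}$. It is *maximal* if its image is maximal.

### Results

**Theorem A.** *The stack $\mathfrak A$ has a canonical coherent log structure with the following properties.*

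1. *For every point $s$ of type $\Delta$ there are strict smooth morphisms $\mathfrak A\leftarrow V\to Y_\Delta$ and a point of $V$ over $s$ at which all $t_\rho$ vanish.*
2. *The integralization of $\mathfrak A$ is $\mathfrak A^{\rm main}$.*
3. *The maximal saturated faces are exactly the components of the normalization of $\mathfrak A$.*

**Theorem B.**

1. *The stack $\mathfrak A^{\rm main}$ is smooth for $g\le4$. For $g\ge5$ it is not unibranch, hence not normal.*
2. *For $g\ge8$ the map $\nu$ is not injective. In particular $\overline A_g^{\rm main}$ is not normal.*

Thus Conjecture D is true once its faces are taken étale locally and saturated. Read literally, it fails for $g\ge5$ for every log structure, because the fine faces of [PR] are closed substacks. We do not decide whether the coarse space is normal for $g=5,6,7$.

Two pointed schemes or stacks are *smoothly equivalent* if they receive smooth pointed maps from a common scheme. A *monoid singularity* is the vertex of $\operatorname{Spec}\mathbb C[N]$, where $N$ is finitely generated, cancellative and has no nonzero units. This includes all affine toric singularities, normal or not.

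**Theorem C.** *Every point of $\mathfrak A^{\rm main}$ is smoothly equivalent to a monoid singularity. Conversely, up to smooth equivalence, each monoid singularity occurs on both $\mathfrak A^{\rm main}$ and $\overline A_g^{\rm main}$ for all sufficiently large $g$. Hence every normal toric singularity occurs on $\overline A_g^{\rm Vor}$ for large $g$.*

As an illustration of (1), Section 8 exhibits a stable curve with non-planar dual graph whose compactified Jacobian lies on no extra component, contrary to a conjecture in [A2, §5].

**Sources of the methods.** Our wall parameters generalize the canonical log structure of a node [Ka]. Gluing along walls and checking consistency at joints is the method of [GHS]. Related binomial equations for Stanley–Reisner surfaces appear in [Ch]. Products with a segment were used by Santos [S]. Theorem C is in the spirit of [V] and [CNS], and Lemma 7.2 is akin to Kühne's universality theorem for $0/1$ vectors [Kü].

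The proof of Theorem B(2), in Section 6, is independent of Theorem A.

## 2. Recollections

Points are closed points, and "near $s$" means on an étale neighbourhood of $s$. Fans are complete, and their cones may share a linear subspace.

A *face algebra* of a fan in a lattice $\Lambda$ is a graded algebra $\bigoplus_{x\in\Lambda}\mathbb Cz^x$ in which $z^xz^y\ne0$ exactly when $x,y$ lie in a common cone. It is Cohen–Macaulay, because it has the usual right resolution by the toric rings of the cones of codimension $0,1,2,\dots$.

Let $(G,P,\Theta)$ be a point of $\mathfrak A$. Write $1\to T\to G\to A\to0$, with $T$ a torus with character lattice $X$ and $A$ an abelian variety. The *type* of the point is an $X$-periodic paving $\Delta$ of $X_{\mathbb R}$ by lattice polytopes. We use the following facts from [A1, §§4–5] and [AN].

**(F1)** There is a $G$-equivariant étale $X$-cover $\tilde P=G\times^TZ\to P$, where $Z$ is a connected reduced union of the projective toric varieties of the cells. The $T$-orbits in $Z$ correspond to the cells, on which $X$ acts by translation. The orbits of the cells containing a cell $\delta$ form an affine open set $Z_\delta$. Its ring is a face algebra of the *star* of $\delta$, the fan of tangent cones along $\delta$.

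**(F2)** The pullback $\tilde L$ of $\mathcal O(\Theta)$ is $T$-linearized, and $y\in X$ twists the linearization by the character $y$. It is the tensor product of bundles induced from a principal polarization $L_A$ of $A$ and from a linearized bundle $L_Z$ on $Z$. Over the orbit closure of $\delta$, the divisor has an equation $\sum_{v\in\delta\cap X}\theta_v$ with $\theta_v\neq0$ of weight $v$. Moreover $H^1(P,\mathcal O(\Theta))=0$.

**(F3)** The types of points of $\mathfrak A^{\rm main}$ are the Delaunay pavings. By Mumford's construction, each of them occurs with every extension $G$ of a principally polarized $A$ by $T$.

The sets $Z_v$, $v\in X$, cover $Z$. Their nonempty intersections have only constant invariant functions, and their nerve is that of the cover of $X_{\mathbb R}$ by open stars. Hence
$$H^0([Z/T],\mathcal O)=\mathbb C,\qquad H^i([Z/T],\mathcal O)=0\quad(i>0).\tag{2}$$

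## 3. The logarithmic structure

Let $(G,P,\Theta)$ be a family over a scheme $S$ of finite type, and put $\mathcal P=[P/G]$. The toric rank of $G$ may vary. We read off the smoothing parameters from the étale local structure of $\mathcal P$.

### Slices

Let $\Sigma$ be a fan of strictly convex cones in a lattice $\Lambda$, and put $T_\Lambda=\operatorname{Hom}(\Lambda,\mathbb G_m)$. A *slice* with fan $\Sigma$ is a representable étale $S$-morphism
$$[\operatorname{Spec}B/T_\Lambda]\to\mathcal P,\qquad B=\bigoplus_{x\in\Lambda}\mathcal O_Sz^x,$$
such that $z^xz^y$ is a unit multiple of $z^{x+y}$ whenever $x,y$ lie in a common cone. It is *centred* at an orbit of $P_s$ if its fibre over $s$ has a fixed point mapping to that orbit.

Over a point, $[Z_\delta/T]$ is a slice centred at the orbit of $\delta$, after setting the invertible monomials equal to $1$. We call it the *standard* slice. In the same way, inverting the monomials of a cone of $\Sigma$ turns a slice into one of lower rank.

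**Lemma 3.1.**

(a) *Near $s$, every orbit of $P_s$ is the centre of a slice with the same fan as the standard slice.*

(b) *Two slices centred at the same orbit are identified near $s$, over $\mathcal P$, by an isomorphism of graded algebras. It is unique up to $T_\Lambda(\mathcal O_S)$.*

(c) *Every fibre of a slice with fan $\Sigma$ is a face algebra of a coarsening of $\Sigma$. After its invertible monomials are set equal to $1$, it is a standard slice.*

*Proof.* The stack $\mathcal P$ has separated diagonal and its stabilizers are tori. By [AHR1, Theorem 1.1] and [AHR2, Theorem 1.1], a point with stabilizer $T_\Lambda$ has a representable étale neighbourhood $[\operatorname{Spec}B/T_\Lambda]$ with a fixed point over it.

Given two such neighbourhoods, the same theorem applied to their fibre product gives a third dominating both. By Luna's fundamental lemma [AHR2], after shrinking, the third is obtained from each of them by an étale base change on the spectrum of invariants. For slices the ring of invariants is $\mathcal O_S$, so the two stacks become isomorphic near $s$. The pointed isomorphism is unique near $s$, by étaleness.

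Near $s$, a line bundle on a slice is determined by its weight at the centre, by Nakayama's lemma. So the isomorphism lifts to the tautological $T_\Lambda$-torsors, uniquely up to $T_\Lambda(\mathcal O_S)$. This proves (b).

For (a), compare the fibre of a neighbourhood $[\operatorname{Spec}B/T_\Lambda]$ with the standard slice in this way. The fibre of $\operatorname{Spec}B_0\to S$ then has an isolated reduced point, over which $B$ is standard. Since $B$ is flat over $S$, the map $\operatorname{Spec}B_0\to S$ is étale there. Replace $S$ by a neighbourhood of this point in $\operatorname{Spec}B_0$. Each $B_x$ is now finite flat of rank one. The condition on products holds in the fibre. It therefore holds nearby, since $\bigoplus_{x\in\kappa}B_x$ is finitely generated for each cone $\kappa$.

For (c), the degrees of the invertible monomials in the fibre form a saturated subgroup. Setting these monomials equal to $1$ gives an algebra with a fixed point and constant invariants. It is standard by the proof of (b). The condition on products says that $\Sigma$ refines the resulting fan. ∎

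### Wall parameters and holonomy

A slice of rank one has the form $\mathcal O_S[u,v]/(uv-t)$. A *wall parameter* is such a slice together with a generator $w=u\otimes v$ of $B_1\otimes B_{-1}$. Put $\alpha(w)=t$. The torus acts trivially on $B_1\otimes B_{-1}$. So by Lemma 3.1(b), the germs of parameters centred at a given wall form a torsor under $\mathcal O_{S,s}^*$.

Along a wall of a slice of any rank, the algebra is
$$\mathcal O_S[u,v,z^{\pm1}]/(uv-t),\qquad \deg v=-\deg u,\quad n(\deg u)=1.\tag{3}$$
Here $z$ stands for several variables and $n$ is the primitive normal. The open sets $v\ne0$ and $u\ne0$ are the $T_\Lambda$-torsors belonging to the two adjacent maximal cones.

The parameter $w=u\otimes v$ defines an isomorphism between these torsors, which we call *transport*. It sends the point $(v,z)=(1,1)$ to the point $(u,z)=(1,1)$. Directly from (3), transport depends only on $w$ and has three properties.

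(i) Replacing $w$ by $\lambda w$ multiplies it by $n(\lambda)^{-1}$.

(ii) If $t=1$, it is the identity.

(iii) Suppose it sends $p$ to $p'$. Then functions $f$ of weight $x$ on (3) correspond bijectively to pairs of values satisfying
$$f(p)=t^{n(x)}f(p')\ \text{ if }n(x)\ge0,\qquad f(p')=t^{-n(x)}f(p)\ \text{ if }n(x)\le0 .$$

Now take a slice of rank two, with parameters $w_1,\dots,w_k$ for its rays in cyclic order. Transport once around the origin is multiplication by an element $\gamma\in T_\Lambda(S)$, the *holonomy*.

**Lemma 3.2.** *Consider a cycle of charts (3) around a joint, with holonomy $\gamma$. Compatible functions of weight $x$ on these charts, invertible on the torsor of a cone containing $x$, exist if and only if (1) holds for $x$.*

*Proof.* By (iii), the value on that torsor determines the other values successively, in both directions, until a cone containing $-x$ is reached. The two results agree exactly when (1) holds. ∎

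In a slice, $z^x$ is such a function. Hence the relations
$$x(\gamma)\prod_{n_i(x)>0}w_i^{\,n_i(x)}=\prod_{n_i(x)<0}w_i^{-n_i(x)}\qquad(x\in\Lambda)\tag{4}$$
hold after applying $\alpha$. By (i), they do not depend on the choice of the $w_i$.

**Definition.** For $U\to S$ étale, take the commutative monoid generated by the group $\mathcal O^*(U)$ and the isomorphism classes of wall parameters over $U$. Impose $\lambda\cdot[w]=[\lambda w]$, and impose (4) for all slices of rank two over $U$. Let $M_S$ be the log structure associated with this presheaf and the map $\alpha$.

The definition involves no choices, so it gives a log structure on the étale site of $\mathfrak A$.

### Coherence

We first compute the stalk at $s$. A parameter with $\alpha(w)(s)\ne0$ is identified with a unit, and we may normalize it so that $\alpha(w)=1$. Every other parameter is centred at a wall. By Lemma 3.1(c) and (ii), a slice of rank two falls into one of three cases, according to the fan of its fibre.

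* The fan has no walls. Then (4) is trivial.
* The fan consists of two half-planes. Then exactly two opposite rays have $\alpha(w_i)(s)=0$, and they are centred at the same wall. If their parameters correspond under Lemma 3.1(b), then $\gamma=1$. So (4) says exactly that corresponding parameters are equal.
* The slice is centred at a joint. Then (4) is the set of relations of that joint.

Thus $M_{S,s}$ is generated over $\mathcal O_{S,s}^*$ by one parameter for each wall of the type of $s$, subject to (4) for each joint.

**Proposition 3.3.** *Let $s$ have type $\Delta$. Choose parameters $w_\rho$, $\rho\in W$, near $s$, and put $t_\rho=\alpha(w_\rho)$. For every $s'$ near $s$, the stalk $M_{S,s'}$ is generated over $\mathcal O^*_{S,s'}$ by the $w_\rho$. Its defining relations are (4) for the joints of $\Delta$, and $w_\rho=t_\rho$ whenever $t_\rho(s')\ne0$.*

*Proof.* Take a slice centred at the closed orbit of $P_s$. Its fan $\Sigma$ is the star of $0$ in $\Delta$. Its image is open and contains $\mathcal P_s$. Since $P$ is proper, we may shrink $S$ so that the slice is surjective. We may also assume that its localizations along walls and joints agree with the chosen slices.

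Let $\Delta'$ be the type of $s'$. By Lemma 3.1(c), the fibre of the slice over $s'$ belongs to a coarsening $\Sigma''$ of $\Sigma$. By surjectivity, its closed point maps to the closed orbit of $P_{s'}$. So $\Sigma''$ is the pullback of the star of $0$ in $\Delta'$.

Let $E$ be the union of the walls $\rho$ of $\Delta$ with $t_\rho(s')=0$. On the open star of each $v\in X$, it agrees with the union of the walls of $v+\Sigma''$. These stars cover $X_{\mathbb R}$. Hence the regions cut out by $E$ are locally convex, and so convex. They form a periodic paving $\Delta''$ with star $\Sigma''$, pulled back from the quotient by the common linear subspace of $\Sigma''$.

A periodic lattice paving is determined by its star at $0$. Indeed, the edges at $0$ are the primitive vectors of the rays, and the tangent cone of a cell at one end of an edge determines the one at the other end. Therefore $\Delta''$ is the pullback of $\Delta'$.

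Every wall or joint of $\Sigma''$ contains one of $\Sigma$. So our presentation includes every generator and every relation of $M_{S,s'}$ found above. It remains to check that it identifies the generators belonging to the same wall of $\Delta'$.

After translation, two such walls of $\Delta$ lie in one wall of $\Delta''$. They are joined by a chain of walls meeting along joints interior to that wall. At each of these joints we are in the half-plane case, so (4) imposes the required identification. ∎

## 4. Deformations: proof of Theorem A(1)

Let $U\to\mathfrak A$ be an étale neighbourhood of $s$ on which Proposition 3.3 holds. Rescaling the $w_\rho$ gives a family with wall parameters over $U\times\mathbb G_m^W$. This defines a map
$$\Phi=(\gamma,t):U\times\mathbb G_m^W\longrightarrow\prod_\tau T_\tau\times\mathbb A^W$$
satisfying (1). We show that near $(s,1)$ it factors through $Y_\Delta$ and is smooth. Proposition 3.3 then says that it is strict.

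**Step 1: infinitesimal families.** Consider a deformation with wall parameters over an Artin local $\mathbb C$-algebra $R$. The group $G$ is an extension of an abelian scheme $A$ by $T$. The cover $\tilde P$ and its $G$-action lift uniquely from the closed fibre.

The $A$-torsor $[\tilde P/T]\to[\tilde P/G]$ is trivial on the closed fibre, hence trivial by (2). So there is an equivariant map $\pi:\tilde P\to A$, and $\tilde P=G\times^TZ$ with $Z=\pi^{-1}(0)$.

Maps $[Z/T]\to A$ are constant on the closed fibre, hence constant by (2). So $y\in X$ covers the translation by an element $d(y)\in A(R)$. Lift $d$ to a homomorphism $\tilde d:X\to G(R)$. Then $S_y=\tilde d(y)^{-1}\circ y$ defines a $T$-equivariant action of $X$ on $Z$.

Choose, $X$-equivariantly, an $R$-point in each open orbit of $Z$. Transport across $\rho$ is then an element $g_\rho\in T(R)$, and $\gamma=\partial g$. Hence $\gamma\in K_\Delta(R)$. Since this holds for every $R$, the map $\Phi$ factors through $Y_\Delta$ near $(s,1)$.

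Let $Z^\circ\subset Z$ be the union of the orbits of codimension at most one. It is recovered from $(g_\rho,t_\rho)$ by gluing the charts (3) along the open orbits.

Now let $R'\to R$ be a small extension with kernel $I$, and let $(\gamma',t')\in Y_\Delta(R')$ lift $(\gamma,t)$. We must lift the family and its parameters so as to induce $(\gamma',t')$.

**Step 2: lifting $Z$.** The map $T^W\to\operatorname{im}\partial$ is smooth, so we can lift $g$ to $g'$ with $\partial g'=\gamma'$. Gluing the charts (3) according to $(g',t')$ gives a flat lift $Z'^\circ$ of $Z^\circ$, with actions of $T$ and $X$.

We use a standard extension criterion. Let $V_0$ be an affine Cohen–Macaulay scheme, and let $V^\circ$ be a flat deformation over $R'$ of an open set whose complement has codimension at least two. Suppose $\Gamma(V^\circ,\mathcal O)\to\Gamma(V_0,\mathcal O)$ is surjective. Then $\operatorname{Spec}\Gamma(V^\circ,\mathcal O)$ is the unique flat deformation of $V_0$ extending $V^\circ$. Indeed, by induction on length, surjectivity makes the functor $N\mapsto\Gamma(V^\circ,\mathcal O\otimes_{R'}N)$ exact on finite $R'$-modules.

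For a joint $\tau$, the criterion applies to $Z_\tau$ by Lemma 3.2, because $(\gamma',t')$ satisfies (1). So $Z'^\circ$ extends over all orbits of codimension two.

Now let $v$ be a vertex. In the closed fibre, the complement in $Z_v$ of the orbits of codimension at least three has $H^1(\mathcal O)=0$, since $Z_v$ is Cohen–Macaulay. So functions lift, and the criterion applies again.

By uniqueness these extensions glue to a flat lift $Z'$ of $Z$, and both actions extend.

**Step 3: lifting the polarization.** Linearized bundles on $\tilde P$ are bundles on $[\tilde P/T]=A\times[Z/T]$. By (F2) and (2), we have $\tilde L=L_A\boxtimes L_Z$ over $R$.

A character $y$ defines the bundle $c(y)\boxtimes\chi^y$. Here $c:X\to A^t$ classifies $G$, and $\chi^y$ is the bundle on $[Z/T]$ given by $y$. Let $\lambda:A\to A^t$ be the polarization. The twisting property in (F2) means that
$$\lambda(d(y))=c(y),\qquad S_y^*L_Z\cong L_Z\otimes\chi^y.\tag{5}$$

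Lift $(A,L_A)$ and $c$ to $R'$; these liftings are unobstructed. This gives $G'$. Put $d'=\lambda'^{-1}c'$, and lift $\tilde d$ to $\tilde d':X\to G'(R')$ over $d'$. By (2), line bundles on $[Z/T]$ lift uniquely up to isomorphism. Hence $L_Z$ lifts, and (5) holds over $R'$.

Let $y$ act on $\tilde P'=G'\times^TZ'$ by $\tilde d'(y)S_y$. For a basis $y_i$ of $X$, (5) provides lifts $\phi_i$ of these maps to $\tilde L'$. We choose them to extend the given lifts over $R$. They satisfy $\phi_ib=y_i(b)\,b\phi_i$ for $b\in T$, and their commutators are scalars in $1+I$.

Multiply both $\phi_i$ and $\tilde d'(y_i)$ by an element $b_i\in\ker(T(R')\to T(R))$. This multiplies $[\phi_i,\phi_j]$ by $y_i(b_j)/y_j(b_i)$. The values $y_i(b_j)\in1+I$ are arbitrary, so we can make all commutators trivial. This does not change $Z'$ or the $S_y$.

The quotient by $X$ is a lift $(G',P',L')$. Since $H^1(P,\mathcal O(\Theta))=0$ on the closed fibre, the divisor lifts too. By construction the wall parameters induce $(\gamma',t')$. Hence $\Phi$ is smooth at $(s,1)$. ∎

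## 5. Faces and the main component

**Proof of Theorem A(2) and A(3).** The locus where all $t_\rho$ are nonzero is $\mathcal A_g$. In $Y_\Delta$ this locus is $\operatorname{Spec}\mathbb C[H_\Delta^{\rm gp}]$, whose closure is the reduced scheme $\operatorname{Spec}\mathbb C[H_\Delta^{\rm int}]$. Closures commute with smooth pullback, which proves (2).

By Theorem A(1), the finite map $\mathcal F^{\rm fs}\to\mathfrak A$ is smooth-locally a pullback of
$$\coprod_F\operatorname{Spec}\mathbb C[F^{\rm sat}]\to Y_\Delta$$
along a smooth map. Its source is therefore normal. The dense open subset $\coprod_F\operatorname{Spec}\mathbb C[F^{\rm gp}]$ maps to $Y_\Delta$ by a bijective monomorphism. So each saturated face is the normalization of its image, distinct saturated faces have distinct images, and these irreducible images cover $\mathfrak A$. The maximal images are the irreducible components. ∎

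We record a simple observation.

$(*)$ Let $H$ be a fine monoid. A point of $\operatorname{Spec}\mathbb C[H]$ at which all non-units vanish is smoothly equivalent to the vertex of $\operatorname{Spec}\mathbb C[H/H^\times]$.

Indeed, the projection to $\operatorname{Hom}(H^\times,\mathbb G_m)$ is equivariant under $\operatorname{Hom}(H^{\rm gp},\mathbb G_m)$. This group acts transitively on the base, and the fibre over $1$ is $\operatorname{Spec}\mathbb C[H/H^\times]$.

Define
$$E_\Delta=\mathbb Z^W\Big/\Big\langle\sum_in_i(x)[\rho_i]:\ \tau\in J,\ x\in X\Big\rangle,$$
and let $Q_\Delta\subset E_\Delta$ be the monoid generated by the classes $[\rho]$. Theorem A and $(*)$ give the first assertion of Theorem C in a precise form.

**Corollary 5.1.** *A point of $\mathfrak A^{\rm main}$ of type $\Delta$ is smoothly equivalent to the vertex of $\operatorname{Spec}\mathbb C[Q_\Delta]$.*

To compute $Q_\Delta$, let $D$ be an abelian group. For a wall $\rho$ between maximal cells $\sigma$ and $\sigma'$, let $n_\rho$ be the primitive affine function vanishing on $\rho$ and positive on $\sigma'$. Since $X_{\mathbb R}$ is simply connected, a homomorphism $p:E_\Delta\to D$ is the same as a family of affine functions $f_\sigma:X\to D$, modulo one global affine function, such that
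$$f_{\sigma'}-f_\sigma=p(\rho)\,n_\rho$$
with $p$ periodic. We call $p(\rho)$ the *bend* along $\rho$.

Putting $f(v)=f_\sigma(v)$ for $v\in\sigma\cap X$ defines a function on $X$. By periodicity it is quadratic: $f(x+y)-f(x)-f(y)+f(0)$ is bilinear.

If $\Delta$ is a unimodular triangulation, every quadratic function has a unique affine interpolation on each simplex. In that case
$$E_\Delta=\operatorname{Sym}^2X,$$
and $[\rho]$ is the bend of the universal quadratic function $f:X\to\operatorname{Sym}^2X$, which satisfies $f(x+y)=f(x)+f(y)+xy$.

**Proof of Theorem B(1).** In rank at most four, Delaunay triangulations are unimodular and their second Voronoi cones are basic (Voronoi; see [DHS, Theorem 2] for the latter).

For such a triangulation, the classes $[\rho]$ span the dual of the Voronoi cone. Each is primitive, because $n_\rho(n_\rho+1)/2$ has bend $1$ along $\rho$. So they include the primitive generators of the dual cone, and $Q_\Delta$ is free. For a coarser Delaunay paving, $Q_\Delta$ is the quotient of such a monoid by the face generated by the erased walls. It is again free. Hence $\mathfrak A^{\rm main}$ is smooth for $g\le4$.

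For $g\ge5$, consider the affine lattice of rank five
$$X=\{a\in\mathbb Z^6\cup(\tfrac12+\mathbb Z)^6:\ \textstyle\sum a_i=1\}.$$
On it $|a|^2\ge1$, with equality exactly at the six unit vectors. So their convex hull $\sigma$ is a cell of a Delaunay paving $\Delta$. The facet functions $2a_i$ of $\sigma$ are all congruent modulo $2$.

Assign this common $\mathbb Z/2$-valued function to $\sigma$, its translates to the translates of $\sigma$, and $0$ to all other cells. No two translates of $\sigma$ share a facet. We obtain $p:E_\Delta\to\mathbb Z/2$, equal to $1$ exactly on the facets of the translates of $\sigma$.

Let $\rho$ be a facet of $\sigma$. It is neither centrally symmetric nor parallel to another facet, so $p(-\rho)=0$. Thus $[\rho]-[-\rho]\ne0$.

On the other hand, every homomorphism $E_\Delta\to\mathbb Q$ comes from interpolating a quadratic function, which is even up to an affine function. It therefore kills $[\rho]-[-\rho]$. So $E_\Delta$ has torsion, and $\operatorname{Spec}\mathbb C[Q_\Delta]$ has several components through its vertex. Now apply (F3) and Corollary 5.1. ∎

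## 6. The map from the Voronoi compactification is not injective

For a Delaunay paving $\Delta$, let $L_\Delta\subset\operatorname{Sym}^2X$ be the subgroup generated by the elements $\sum\lambda_vf(v)$. Here $f$ is the universal quadratic function, and $\lambda$ runs over the integral affine dependencies among the vertices of a cell.

**Lemma 6.1.** *Suppose $\Delta$ has rank $g$ and is refined by a unimodular triangulation. If $L_\Delta$ is not saturated in $\operatorname{Sym}^2X$, then $\nu$ is not injective.*

*Proof.* Let $\varphi$ be an integral positive definite form with Delaunay paving $\Delta$. For a homomorphism $b:\operatorname{Sym}^2X\to\mathbb C^*$, consider the principally polarized abelian variety over $\mathbb C((q))$ with theta series $\sum_xb(f(x))\,q^{\varphi(x)}z^x$.

Its stable limit is given by Mumford's construction ([AN], [A1, §5.7]). Because of the unimodular refinement, the cover $\tilde P$ is embedded by the terms $\xi_x$ of the series. The component of a cell $\sigma$ is the closure of the set
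$$\xi_x=0\ \ (x\notin\sigma),\qquad\prod_{v\in\sigma\cap X}\xi_v^{\lambda_v}=b\Big(\sum\lambda_vf(v)\Big)\ \text{ for all }\lambda .$$
The torus acts on $\xi_x$ with weight $x$, the lattice shifts the indices, and the divisor is $\sum\xi_x=0$. So the limit in $\mathfrak A$ depends only on $b|_{L_\Delta}$.

The Voronoi cone of $\Delta$ spans the annihilator of $L_\Delta$. So its stratum in $\overline A_g^{\rm Vor}$ is the quotient of $\operatorname{Hom}(L_\Delta^{\rm sat},\mathbb C^*)$ by the stabilizer of $\Delta$ in $GL(X)$. The limit there is the class of $b|_{L_\Delta^{\rm sat}}$.

The stabilizer fixes the trivial character. Hence $b=1$, and any $b$ trivial on $L_\Delta$ but not on $L_\Delta^{\rm sat}$, give different points with the same image. ∎

### Staircases

Let $\Delta_1$ be a unimodular Delaunay triangulation of a lattice $X_1$, defined by a form $\varphi_1$. Let $\ell$ be a real linear form on $X_1$. On $X=X_1\oplus\mathbb Z\omega$ consider
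$$\varphi(x,t)=\varphi_1(x)+t^2-\varepsilon\,t\,\ell(x).$$
For small $\varepsilon>0$, its Delaunay paving $\Delta_1^\ell$ subdivides each prism $\delta\times[0,1]$ according to the heights $-t\ell(x)$. The maximal cells are
$$\sigma(\delta,u)=\operatorname{conv}\big(\{(v,0):\ell(v)\le\ell(u)\}\cup\{(v,1):\ell(v)\ge\ell(u)\}\big),$$
where $u$ and $v$ denote vertices of $\delta$. We regard edges as vectors, and read off two facts.

* If $\ell$ is generic, $\Delta_1^\ell$ is a unimodular triangulation. Up to sign, its edges are $\omega$, the edges $x$ of $\Delta_1$, and $x+\omega$ for those edges with $\ell(x)>0$.
* In general, the dependencies in a cell are generated by those of the vertical parallelograms. So $L_{\Delta_1^\ell}$ is generated by the products $\omega x$, where $x$ is an edge of $\Delta_1$ with $\ell(x)=0$.

The *Freudenthal triangulation* of $\mathbb Z^n$ is the Delaunay triangulation of the lattice $A_n^*$. Let $e_1,\dots,e_n$ be the standard basis and put $e_0=-\sum e_i$. Its simplices are the convex hulls of the closed lattice paths that use each of $e_0,\dots,e_n$ once. It is unimodular. Its edges are the sums $e_I=\sum_{i\in I}e_i$ over proper nonempty subsets $I\subset\{0,\dots,n\}$. Up to sign, these are the nonzero $0/1$ vectors.

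**Lemma 6.2.** *In every rank at least $7$ there are a unimodular Delaunay triangulation and a primitive sublattice $\Lambda$ of rank three such that the edges lying in $\Lambda$ generate a subgroup of index two.*

*Proof.* Start with the Freudenthal triangulation of $\Lambda=\mathbb Z^3$. Up to sign it has four short edges $e_i$ and three long edges $e_i+e_j$. The long edges generate a subgroup of index two. We remove the short edges one at a time, each at the cost of one dimension.

Suppose $\Lambda$ is primitive in $X_1$, and the edges of $\Delta_1$ in $\Lambda$ are the long edges and some of the short ones. Write $\{0,1,2,3\}=\{i,j,k,l\}$. Define linear forms $h$ and $\ell$ on $\Lambda$ by their values on $(e_i,e_j,e_k,e_l)$:
$$h=(1,-1,0,0),\qquad\ell=(-1,-3,2,2).$$
Extend $\ell$ to $X_1$ and perturb it to be generic. Embed $\Lambda$ primitively in $X_1\oplus\mathbb Z\omega$ by $x\mapsto x+h(x)\omega$.

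The image of $x$ is an edge of $\Delta_1^\ell$ exactly when $x$ was an edge and $h(x)\in\{0,\operatorname{sign}\ell(x)\}$. The long edge $e_i+e_j$ has $h=0$. The long edges $e_i+e_k$ and $e_i+e_l$ have $h=1$ and $\ell>0$. So all three survive. The vector $e_i$ has $h=1$ and $\ell<0$, so it does not.

Four such steps give the example in rank $7$. Further steps with $h=0$ give all higher ranks. ∎

**Proof of Theorem B(2).** Take $\Delta_1$ and $\Lambda$ from Lemma 6.2 in rank $g-1$. Choose a rational $\ell$ that vanishes on $\Lambda$ and on no edge outside $\Lambda$. Then $L_{\Delta_1^\ell}$ has index two in $\omega\Lambda$. A generic perturbation of $\ell$ gives a unimodular refinement, so Lemma 6.1 applies. ∎

## 7. Universality

Let $\Delta_1$ be the Freudenthal triangulation of $X_1=\mathbb Z^n$, with $n\ge2$. Let $F_\ell\subset X_1$ be the monoid generated by the edges $x$ with $\ell(x)\ge0$.

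**Proposition 7.1.** *For generic $\ell$ we have $Q_{\Delta_1^\ell}\cong F_\ell\oplus\mathbb N^{\binom{n+1}2+1}$.*

*Proof.* Order $X_1$ by $\ell$. Put $x_+=\max(x,0)$ and $\bar x=-\omega x\in\operatorname{Sym}^2X$. If $f_1$ is the universal quadratic function of $X_1$, then that of $X$ is
$$f(x,t)=f_1(x)-t\bar x+\tbinom t2\omega^2 .$$
Its affine interpolation on $\sigma(\delta,u)$ is determined by
$$(v,t)\longmapsto f_1(v)-t\bar u-\overline{(v-u)_+}\qquad(v\text{ a vertex of }\delta).$$
We compute the bends along the three kinds of walls.

*Walls inside a prism.* The bend between $\sigma(\delta,u)$ and $\sigma(\delta,u')$, for consecutive vertices $u<u'$, is $\overline{u'-u}$. These bends generate $\bar F_\ell$.

*Walls $\delta\times\{0\}$.* The bend is $\omega^2-\overline{(\max\delta-\min\delta)}$. Let $I^+=\{i:e_i>0\}$. Then $e_{I^+}$ is the largest edge, and $e_{I^+}-e_I\in F_\ell$ for every $I$. So these bends include $s=\omega^2-\bar e_{I^+}$, and they all lie in $s+\bar F_\ell$.

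*Walls over a wall $\rho$ of $\Delta_1$.* For some $v$ and $i\ne j$, the wall $\rho$ contains $v$ and $v+e_i+e_j$, and the two opposite vertices are $v+e_i$ and $v+e_j$. Sort these four points as $y_1<y_2<y_3<y_4$. Then $d=y_2-y_1=y_4-y_3$ is a positive edge depending only on $\{i,j\}$.

The walls over $\rho$ are indexed by the vertices $u$ of $\rho$. Put
$$\psi=(y_1-u)_++(y_4-u)_+-(y_2-u)_+-(y_3-u)_+ .$$
Its values are as follows.

| | $u\le y_1$ | $y_1\le u\le y_2$ | $y_2\le u\le y_3$ | $y_3\le u\le y_4$ | $y_4\le u$ |
|---|---|---|---|---|---|
| $\psi$ | $0$ | $u-y_1$ | $d$ | $y_4-u$ | $0$ |
| $d-\psi$ | $d$ | $y_2-u$ | $0$ | $u-y_3$ | $d$ |

If $e_i$ and $e_j$ have the same sign, then $y_1,y_4\in\rho$ and the bend is $-e_ie_j+\bar\psi$. Here $\psi\in F_\ell$, and $\psi=0$ for $u=y_1$. Put $s_{ij}=-e_ie_j$.

If they have opposite signs, then $y_2,y_3\in\rho$ and the bend is $-e_ie_j-\bar\psi$. Here $d-\psi\in F_\ell$, and $d-\psi=0$ for $u=y_2$. Put $s_{ij}=-e_ie_j-\bar d$.

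In both cases the bends include $s_{ij}$ and lie in $s_{ij}+\bar F_\ell$.

So $Q_{\Delta_1^\ell}$ is generated by $\bar F_\ell$, $s$ and the $s_{ij}$, $0\le i<j\le n$. The elements $s$ and $s_{ij}$ form a basis of $\operatorname{Sym}^2X/\omega X_1$, so the sum is direct. ∎

**Lemma 7.2.** *Let $N$ be a fine monoid with no nonzero units. For some $m$ and $n$, with $N'=N\oplus\mathbb N^{m+1}$, there is a homomorphism $a:\mathbb Z^n\to N'^{\,\rm gp}$ such that:*

(a) *every $0/1$ vector maps into $N'\cup(-N')$;*

(b) *up to sign, these images include generators of $N'$;*

(c) *$\ker a$ is generated by $0/1$ vectors.*

*Proof.* Choose generators $h_1,\dots,h_m$ of $N$, with repetitions allowed, whose group of relations is generated by finitely many relations
$$h_k=\sum_{i\in I}h_i,\qquad k\notin I.\tag{6}$$
To arrange this, start with any finite presentation. Adjoin the common value of the two sides of each relation, and enough copies of the generators.

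Let $s_1,\dots,s_m,s_\infty$ be the basis of $\mathbb N^{m+1}$. Write $x\ge y$ if $x-y\in N'$. Define recursively
$$B_i=s_i+\sum_{l<i}(2B_l+h_l)+\sum_{l>i}h_l .$$
The *pool* consists of the $m$ pairs $B_i,\ B_i+h_i$. Let $\Pi$ be its sum, and put $\Omega=\Pi+s_\infty$. The *targets* are the following subsums of the pool:

* $c_i=B_i+\dots+B_m$ for $1\le i\le m+1$, so that $c_{m+1}=0$;
* $(B_k+h_k)+\sum_{i\in I}B_i$ for each relation (6).

Let $a$ send the basis vectors to the pool elements, to $\Omega$, and to $-\Omega-c$ for each target $c$.

(a) Consider a subsum of this list. If the net coefficient of $\Omega$ is positive, the subsum is $\ge0$. If it is negative, the subsum is $\le0$, because $\Omega\ge\Pi$. Otherwise the subsum is $p$ or $p-c$, with $p$ a subsum of the pool and $c$ a target. Write $p-c=\sum_l\delta_l$, where $\delta_l$ is the contribution of the $l$-th pair.

Suppose $p$ and $c$ use equally many elements of every pair. Then $p-c$ is either a sum of elements $h_l$, or equals $\sum_{i\in I'}h_i-h_k$ with $I'\subset I$. The latter is $\le0$ by (6).

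Otherwise let $i$ be the last pair at which the numbers differ. After an overall change of sign,
$$\delta_i\ge B_i,\qquad\delta_l\ge-h_l\ \ (l>i),\qquad\delta_l\ge-(2B_l+h_l)\ \ (l<i).$$
So the sum is $\ge s_i$.

(b) Replacing $B_i$ by $B_i+h_i$ in $c_i$ gives $p-c_i=h_i$. Next let $p$ consist of all pairs before the $i$-th, together with the $B_l+h_l$ for $l>i$. Then $p-c_i=-s_i$. Finally $\Pi+(-\Omega-c_{m+1})=-s_\infty$.

(c) Each entry $-\Omega-c$ forms a zero-sum subset with $\Omega$ and some pool elements. Modulo these subsets, an element of $\ker a$ involves only $\Omega$ and the pool. The elements $\Omega,B_1,\dots,B_m$ are independent modulo $N^{\rm gp}$. So the coefficient of $\Omega$ is zero, and the two coefficients of each pair are opposite. The element is therefore a relation among the $h_i$.

The target of a relation (6) is also equal to $B_k+\sum_{i\in I}(B_i+h_i)$. This gives two zero-sum subsets whose difference is the relation (6). ∎

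**Proof of Theorem C.** The first assertion is Corollary 5.1.

For the converse, let $N$ be given and take $a$ from Lemma 7.2. Let $\ell$ be the composite of $a$ with a real linear form that is positive on $N'\setminus0$. By (a) and (b), $a(F_\ell)=N'$. By (c), $F_\ell^\times=\ker a$. Hence
$$F_\ell/F_\ell^\times\cong N\oplus\mathbb N^{m+1}.$$

Let $\ell'$ be a generic small perturbation of $\ell$, and put $\Delta=\Delta_1^{\ell'}$. Then $F_\ell$ is the localization of $F_{\ell'}$ at a face. By $(*)$ and Proposition 7.1, the singularity of $\operatorname{Spec}\mathbb C[N]$ occurs along a torus orbit of $\operatorname{Spec}\mathbb C[Q_\Delta]$. That orbit has the vertex in its closure. By Corollary 5.1, the singularity therefore occurs in every neighbourhood of every point of $\mathfrak A^{\rm main}$ of type $\Delta$. Such points exist for $g\ge n+1$ by (F3).

For the coarse space, let $g\ge n+2$. Choose such a point for which the polarized abelian part $A$ has automorphism group $\pm1$, and the classifying map $c:X\to A^t(\mathbb C)$ is injective. Then every automorphism of the pair acts on $G$ by $\pm1$.

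Suppose an automorphism acts trivially on $G$. It then preserves each orbit, and acts on the closure of the orbit of a maximal cell $\sigma$ by an element $g_\sigma\in G$. It preserves the principal theta divisor on the closed orbit, so $g_\sigma\in T$. It preserves the divisor of $\sum_{v\in\sigma\cap X}\theta_v$, so $g_\sigma=1$, because $\sigma$ is unimodular. Thus the automorphism group has order at most two.

Every point of $\mathcal A_g$ has an involution, and $\mathfrak A^{\rm main}$ is reduced. So this group acts trivially on the germ of $\mathfrak A^{\rm main}$. The stack and its coarse space therefore have the same singularities near our point.

The statement about $\overline A_g^{\rm Vor}$ follows because $\nu$ is an isomorphism over normal points. ∎

## 8. An example: the complete graph $K_6$

Alexeev conjectured that the compactified Jacobian of a stable curve lies on an extra component exactly when the dual graph is not planar [A2, §5].

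**Proposition 8.1.** *The stack $\mathfrak A$ is smooth at the compactified Jacobian of any stable curve with dual graph $K_6$.*

*Proof.* Here $X=H_1(K_6,\mathbb Z)$, and $\Delta$ is cut out by the hyperplanes $x_e\in\mathbb Z$, where $x_e$ is the coefficient of the edge $e$ [A3]. A set of forms $x_e$ is part of a basis of $X^\vee$ whenever deleting the corresponding edges leaves the graph connected. This holds for any four edges. So the hyperplanes meet transversally along all cells of codimension at most three.

At a joint on the hyperplanes of $e$ and $e'$, write $\gamma_\tau=x_e(a^e_\tau)\,x_{e'}(a^{e'}_\tau)$. Up to orientation, (1) reduces to $t_{\rho'}=a^e_\tau t_\rho$ for the two walls on the hyperplane of $e$, and the analogous equation for $e'$.

Thus $a^e$ is a $\mathbb C^*$-valued $1$-cochain on the dual complex of the subtorus $\{x_e=0\}\subset X_{\mathbb R}/X$. Rescaling the wall parameters changes it by an arbitrary coboundary. Since $\gamma$ is a cocycle, transversality in codimension three shows that each $a^e$ is a cocycle.

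Extend the class of $a^e$ to a character $\alpha_e$ of $X$, written additively. Since $\gamma$ is a coboundary, its class $\sum_e(x_e\wedge\alpha_e)\otimes x_e$ in $H^2(X_{\mathbb R}/X,T)$ vanishes. That is,
$$\sum_e\big(x_e(y)\alpha_e(y')-x_e(y')\alpha_e(y)\big)\otimes x_e=0\qquad(y,y'\in X).$$
Let $y$ be a triangle containing $e$, and $y'$ a triangle avoiding $e$. Only their edges contribute to the sum, and deleting these edges leaves $K_6$ connected. Hence $\alpha_e(y')=0$. The triangles avoiding $e$ generate $\ker x_e$, so $a^e$ is a coboundary.

It follows that $K_\Delta$ is a single orbit of the rescaling action. The fibre of $Y_\Delta$ over $\gamma=1$ is $\mathbb A^{15}$. So $Y_\Delta$ is smooth, and Theorem A applies. ∎

## References

[A1] V. Alexeev, *Complete moduli in the presence of semiabelian group action*, Ann. of Math. 155 (2002), 611–708.

[A2] V. Alexeev, *On extra components in the functorial compactification of $A_g$*, arXiv:math/9905142.

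[A3] V. Alexeev, *Compactified Jacobians and Torelli map*, Publ. RIMS 40 (2004), 1241–1265.

[AN] V. Alexeev, I. Nakamura, *On Mumford's construction of degenerating abelian varieties*, Tohoku Math. J. 51 (1999).

[AHR1] J. Alper, J. Hall, D. Rydh, *A Luna étale slice theorem for algebraic stacks*, Ann. of Math. 191 (2020).

[AHR2] J. Alper, J. Hall, D. Rydh, *The étale local structure of algebraic stacks*, arXiv:1912.06162.

[CV] L. Caporaso, F. Viviani, *Torelli theorem for stable curves*, J. Eur. Math. Soc. 13 (2011), 1289–1329.

[Ch] J. Christophersen, *Deformations of equivelar Stanley–Reisner abelian surfaces*, arXiv:1003.4004.

[CNS] G. Corrigan, N. Nabijou, D. Simms, *Universality for tropical and logarithmic maps*, arXiv:2211.15719.

[DHS] M. Dutour Sikirić, K. Hulek, A. Schürmann, *Smoothness and singularities of the perfect form and the second Voronoi compactification of $\mathcal A_g$*, arXiv:1303.5846.

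[GHS] M. Gross, P. Hacking, B. Siebert, *Theta functions on varieties with effective anticanonical class*, Mem. Amer. Math. Soc. 278 (2022).

[Ka] F. Kato, *Log smooth deformation and moduli of log smooth curves*, Internat. J. Math. 11 (2000).

[Kü] L. Kühne, *The universality of the resonance arrangement and its Betti numbers*, arXiv:2008.10553.

[N] I. Nakamura, *Compactification by GIT-stability of the moduli space of abelian varieties*, arXiv:1406.0174.

[O] M. Olsson, *Compactifying moduli spaces for abelian varieties*, Lecture Notes in Math. 1958, Springer, 2008.

[PR] T. Poiret, D. Ranganathan, *The many faces of a logarithmic scheme*, arXiv:2412.12078.

[S] F. Santos, *Non-connected toric Hilbert schemes*, Math. Ann. 332 (2005).

[V] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006).
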